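\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\ce}{\mathbb{C}}
\newcommand{\Om}{\Omega}
\newcommand{\ar}{\partial}
\newcommand{\sem}{\setminus}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\ze}{\zeta}
\newcommand{\he}{\theta}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{The Density of $p$ Harmonic Measure\\ in Simply Connected Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $\Om\subset\ce$ be a bounded simply connected domain, let $1<p<\infty$, $p\neq2$, and let $\hat\mu$ be the measure associated with a positive $p$ harmonic function vanishing on $\ar\Om$. We prove that $\hat\mu(B(z,r))/r$ has a limit as $r\to0$ for $\hat\mu$ almost every $z$. On the set of cone points the limit is positive and finite, and $\hat\mu$ is equivalent to length. Off this set the limit is $0$ if $p<2$ and $\infty$ if $p>2$. In particular, for $1<p<2$ the measure $\hat\mu$ is always absolutely continuous with respect to $H^1$. This replaces the Makarov type gauges of [LNP11] and [L15] by the optimal one. We also bound the measure of a set by the power $2-p$ of its one dimensional Hausdorff content, and show that this exponent is sharp.
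\end{abstract}

\section{Introduction}

Let $\Om$ be a bounded simply connected domain in the complex plane $\ce$, and let $\om_{}\!\!\omega$ be harmonic measure for $\Om$. Write $B(z,r)$ for the open disk with center $z$ and radius $r$, $H^\la$ for Hausdorff measure with gauge $\la$, and $H^1$ for length. A point of $\ar\Om$ is a {\em cone point} if it is a vertex of an open triangle contained in $\Om$. We denote the set of cone points by $K$.

McMillan [Mc69] proved that $\omega$ and $H^1$ are mutually absolutely continuous on $K$. By work of Makarov [Mak85] and Pommerenke [P86], the rest of $\omega$ lives on a set of zero length. There the ratio $\omega(B(z,r))/r$ has upper limit $\infty$ and, by a theorem of Choi [Ch04], lower limit $0$, almost everywhere. Makarov also showed that $\omega\ll H^{\tilde\la}$, where
\[
\tilde\la(r)=r\exp\big[A\sqrt{\log(1/r)\,\log\log\log(1/r)}\,\big]
\]
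and $A$ is large, and that this fails in general for small $A$.

Now fix $p$, $1<p<\infty$, and a neighborhood $N$ of $\ar\Om$. Let $\hat u\in W^{1,p}(\Om\cap N)$ be a positive weak solution of $\nabla\cdot(|\nabla\hat u|^{p-2}\nabla\hat u)=0$ which vanishes on $\ar\Om$ in the Sobolev sense, and set $\hat u=0$ in $N\sem\Om$. The {\em $p$ harmonic measure} of $\hat u$ is the finite positive measure $\hat\mu$ on $\ar\Om$ determined by
\[
\int|\nabla\hat u|^{p-2}\lan\nabla\hat u,\nabla\phi\ran\,dA=-\int\phi\,d\hat\mu,\qquad\phi\in C_0^\infty(N),\tag{1.1}
\]
where $dA$ is area. Bennewitz and Lewis [BL05] began the study of the size of $\hat\mu$, for quasicircles. Lewis, Nystr\"om and Poggi-Corradini treated all simply connected domains.

\head{Theorem A} ([LNP11]). {\em Let $\la(r)=r\exp[A\sqrt{\log(1/r)\log\log(1/r)}\,]$. If $p>2$, then $\hat\mu$ is concentrated on a set of $\sigma$ finite $H^\la$ measure for some $A(p)\le-1$. If $1<p<2$, then $\hat\mu\ll H^\la$ for some $A(p)\ge1$.}

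\medskip
The best result known to us is the following improvement by Lewis.

\head{Theorem B} ([L15]). {\em If $p>2$, then $\hat\mu$ is concentrated on a set of $\sigma$ finite $H^1$ measure. If $1<p<2$, then $\hat\mu\ll H^{\tilde\la}$ for some $A(p)\ge1$.}

\medskip
Akman, Lewis and Vogel [ALV15] extended the first half of Theorem B to open sets in $\mathbb R^n$ when $p>n$, and Akman [A14] extended Theorem A to more general equations. In this paper we show that no exponential factor is needed, and that for $p\ne2$ the oscillation seen for harmonic measure does not occur.

\head{Theorem 1.} {\em Let $1<p<\infty$, $p\ne2$, let $\Om$ be bounded and simply connected, and let $\hat\mu$ be as in (1.1). Then
\[
\Theta(z)=\lim_{r\to0}\frac{\hat\mu(B(z,r))}{r}
\]
exists in $[0,\infty]$ for $\hat\mu$ almost every $z$, and the following hold.

(a) $\hat\mu$ and $H^1$ are mutually absolutely continuous on $K$, and $0<\Theta<\infty$ almost everywhere on $K$.

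(b) If $1<p<2$, then $\Theta=0$ $\hat\mu$ almost everywhere on $\ar\Om\sem K$.

(c) If $p>2$, then $\Theta=\infty$ $\hat\mu$ almost everywhere on $\ar\Om\sem K$.}

\head{Corollary 1.} {\em (a) If $1<p<2$, then $\hat\mu\ll H^1$, and $\hat\mu(E\sem K)=0$ for every Borel set $E$ of $\sigma$ finite length. If $\ar\Om$ is a rectifiable Jordan curve, then $\hat\mu$ and $H^1$ are mutually absolutely continuous on $\ar\Om$.

(b) If $p>2$, then $\hat\mu$ is concentrated on the union of $K$ and a set of zero one dimensional packing measure. In particular, it is concentrated on a set of $\sigma$ finite one dimensional packing measure.}

\medskip
Packing measure dominates Hausdorff measure, so Corollary 1 strengthens both halves of Theorem B. The disk shows that the gauge $r$ cannot be improved. The last statement in (a) is the F. and M. Riesz theorem for $1<p<2$. Equivalence of $\hat\mu$ and $H^1$ was proved for Ahlfors regular NTA domains by Lewis and Nystr\"om [LN12]. For $p>2$, Akman [A15] constructed domains with boundary of locally finite length in which $\hat\mu$ charges a set of zero length. We do not address the question of how far from $1$ the dimension of $\hat\mu$ can be.

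To state a quantitative version, translate and dilate so that $0\in\Om$ and $d(0,\ar\Om)=2$. Let $u$ be the $p$ capacitary function of $D=\Om\sem\bar B(0,1)$. Thus $u$ is continuous in $\ce$, $p$ harmonic in $D$, equal to $1$ on $\bar B(0,1)$, and equal to $0$ off $\Om$. Let $\mu$ be its $p$ harmonic measure, and put
\[
k=\frac{p-2}{p-1},\qquad\de(z,r)=\frac{\mu(B(z,r))}{r},
\]
\[
E_\la=\{z\in\ar\Om:\ \de(z,r)^{-k}>\la\mbox{ for some }0<r<10^{-6}\},\qquad\la>0.
\]
For large $\la$, the set $E_\la$ is a set of high density when $p<2$ and of low density when $p>2$. Let $H^1_\infty(E)$ be the infimum of $\sum r_i$ over all coverings of $E$ by disks $B(z_i,r_i)$.

\head{Theorem 2.} {\em Let $1<p<\infty$, $p\ne2$. There exists $c$, depending only on $p$, such that the following hold.

(a) $\mu(E_\la)\le c/\la$ for all $\la>0$.

(b) If $p<2$, then $\mu(E)\le c\,H^1_\infty(E)^{2-p}$ for every Borel set $E$.

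(c) Suppose $H^1(K)=0$. If $p<2$, then for every small $\ell>0$ there is a Borel set $E$ with $H^1_\infty(E)\le\ell$ and $\mu(E)\ge\ell^{2-p}/c$. If $p<2$, or if $\ar\Om$ is a quasicircle, then $\liminf_{\la\to\infty}\la\,\mu(E_\la)>0$.}

\medskip
Part (c) applies to the von Koch snowflake, so (a) and (b) are sharp up to the constant. The main step in the proofs is to show that $u$ is related to a second measure in the way that a positive harmonic function is related to its Riesz measure.

\head{Theorem 3.} {\em As $t\to0$, the measures $|\nabla u|\,dH^1|_{\{u=t\}}$ converge weakly to a measure $\nu$ on $\ar\Om$. For some $c=c(p)$ we have $c^{-1}\le\nu(\ar\Om)\le c$, and
\[
c^{-1}\nu(B(w,r/4))\le\max_{\bar B(w,r)}u\le c\,\nu(B(w,40r))\quad\mbox{whenever }w\in\ar\Om,\ 0<r\le10^{-2}.
\]}

Roughly speaking, this makes $\de^{-k}$ a difference quotient of $\nu$ with respect to $\mu$, so that Theorem 2 (a) becomes a maximal inequality. The cone points enter through the next result.

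\head{Theorem 4.} {\em Let $1<p<\infty$, $p\ne2$.

(a) There exists $c_0=c_0(p)\ge10$ such that the following holds for $\mu$ almost every $z$. If there are $b<\infty$ and $r_j\to0$ with $\de(z,r_j)\ge1/b$ and $\de(z,c_0r_j)\le b$ for all $j$, then $z\in K$.

(b) $K$ is a countable union of compact subsets of Lipschitz graphs, and $\mu$ and $H^1$ are mutually absolutely continuous on $K$.}

\medskip
We rely throughout on the gradient estimate of [LNP11]. The pointwise identities in section 4 are elementary and are close to the level curve computations of Longinetti [Lo88] and Alessandrini [Al89]. The linearized operator in section 5 was used for this problem in [BL05]. The idea of deducing flatness from an integral bound on second derivatives is found in [LV07] and [HLMN17], and the flattening map we use is that of Dahlberg, Kenig and Stein. The crosscut argument in subsection 5.2 is modelled on those of \O ksendal [O81] and Kaufman and Wu [KW82] for harmonic measure.

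Section 2 collects known estimates. In section 3 we deduce Theorems 1 and 2 from Theorems 3 and 4, which are then proved in sections 4 and 5 respectively.

\section{Basic Estimates.}

Unless we say otherwise, $c\ge1$ denotes a constant depending only on $p$, which may change from line to line, and $\approx$ means comparability with such constants. We write $z=(x,y)$ and
\[
d(z)=d(z,\ar\Om),\qquad g=|\nabla u|,\qquad M(z,r)=\max_{\bar B(z,r)}u.
\]
Results from [LNP11] are quoted with the numbering of its arXiv version. The first lemma is [LNP11, Lemmas 2.1--2.3].

\head{Lemma 2.1.} {\em Let $O$ be a bounded simply connected domain, $w\in\ar O$, and $0<r<\mathrm{diam}\,O$. Let $\tilde u$ be positive and $p$ harmonic in $O\cap B(w,4r)$, vanish on $\ar O\cap B(w,4r)$, and be extended by zero. Let $\tilde\mu$ be its measure. Then, for some $\alpha=\alpha(p)>0$,
\begin{align*}
&(a)\quad r^{p-2}\int_{B(w,r/2)}|\nabla\tilde u|^p\,dA\le c\sup_{B(w,r)}\tilde u^p,\\
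&(b)\quad|\tilde u(z)-\tilde u(z')|\le c\,(|z-z'|/r)^\alpha\sup_{B(w,2r)}\tilde u\quad\mbox{for }z,z'\in B(w,r),\\
&(c)\quad c^{-1}r^{p-2}\tilde\mu(B(w,r/2))\le\sup_{B(w,r)}\tilde u^{p-1}\le c\,r^{p-2}\tilde\mu(B(w,2r)).
\end{align*}}

We also use Harnack's inequality and the comparison principle freely.

\head{Lemma 2.2.} {\em The function $u$ is real analytic in $D$, and $g\approx u/d$ in $D$. If $z\in\Om\sem B(0,5/4)$ and $0<s\le1/20$, then
\[
|D^2u(z)|\le c\,\frac{g(z)}{d(z)},\qquad|D^2u(z)|^2\le\frac{c(p,s)}{d(z)^2}\int_{B(z,sd(z))}|D^2u|^2\,dA.
\]}

\noindent{\bf Proof:} The first sentence is [LNP11, Theorem 2 and Lemma 4.2]. Note that $B(z,d(z)/13)\subset D$. If $l$ is affine, then $v=u-l$ solves
\[
\Delta v+(p-2)g^{-2}\lan D^2v\,\nabla u,\nabla u\ran=0.
\]
This equation is uniformly elliptic. By $g\approx u/d$ and the interior $C^{1,\beta}$ estimate for $u$, its coefficients satisfy scale invariant H\"older bounds in $B=B(z,sd(z))$. Schauder's estimate gives $|D^2u(z)|\le c(p,s)\,d(z)^{-2}\sup_B|u-l|$. Taking $l=0$ gives the first inequality. For a suitable $l$, the Sobolev--Poincar\'e inequality gives $\sup_B|u-l|\le c\,d(z)\|D^2u\|_{L^2(B)}$, and the second follows. $\Box$

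\medskip
The next lemma is a special case of [LN12, Proposition 3.4].

\head{Lemma 2.3.} {\em If the domain $O$ in Lemma 2.1 is Lipschitz, then $\tilde\mu$ and $H^1$ are mutually absolutely continuous on $\ar O$ near $w$.}

\head{Lemma 2.4.} {\em Let $F\subset\ar O_1\cap\ar O_2$ be compact. Suppose that near each point of $F$ the functions $u_1,u_2$ are as in Lemma 2.1 relative to $O_1,O_2$, with measures $\mu_1,\mu_2$. If $u_1\le Cu_2$ near $F$ and $\mu_2(F)=0$, then $\mu_1(F)=0$.}

\medskip\noindent{\bf Proof:} By Lemma 2.1 (c), $\mu_1(B(z,s))\le c(p,C)\mu_2(B(z,4s))$ for $z\in F$ and small $s$. Sum over a maximal $s$ separated subset of $F$ and let $s\to0$. $\Box$

\head{Lemma 2.5.} {\em Let $z\in\ar\Om$ and $r\le10^{-2}$, and suppose $\mu(B(z,10r))\le b\,\mu(B(z,r))$. Then there exists $\ze\in\Om\cap\bar B(z,2r)$ with $d(\ze)\approx r$ and $g(\ze)^{p-1}\approx(u(\ze)/r)^{p-1}\approx\de(z,r)$. The constants depend only on $p$ and $b$.}

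\medskip\noindent{\bf Proof:} Choose $\ze$ with $u(\ze)=M(z,2r)$. By Lemma 2.1 (c), $M(z,5r)\approx u(\ze)\approx r\,\de(z,r)^{1/(p-1)}$. Then Lemma 2.1 (b) gives $d(\ze)\approx r$, and Lemma 2.2 gives the estimate for $g(\ze)$. $\Box$

\medskip
The level sets $\{u=t\}$, $0<t<1$, are compact smooth curves. By the divergence theorem, the measures $g^{p-1}dH^1|_{\{u=t\}}$ all have mass $\mu(\ar\Om)$, and
\[
g^{p-1}dH^1|_{\{u=t\}}\to\mu\quad\mbox{weakly as }t\to0.\tag{2.6}
\]
Also $\mu(\ar\Om)\le c$, since $g\le c$ on $\ar B(0,3/2)$.

Finally, let $\sigma$ be a finite measure on $\ce$ and let $C>1$. The set of $z$ for which $\sigma(B(z,t))=O(t^3)$ as $t\to0$ is $\sigma$ null, because $H^3(\ce)=0$. Hence, for $\sigma$ almost every $z$ and every $r>0$,
\[
\sigma(B(z,C^{-j}r))\le C^3\sigma(B(z,C^{-j-1}r))\quad\mbox{for some integer }j\ge0.\tag{2.7}
\]
For the Vitali covering lemma, differentiation of measures, and density theorems we refer to [Mat95, chapters 2 and 6].

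\section{Proof of Theorems 1 and 2 (assuming Theorems 3 and 4).}

Since $1-k=1/(p-1)$, Lemma 2.1 (c) and Theorem 3 give, for $z\in\ar\Om$ and $r\le1/200$,
\[
c^{-1}\nu(B(z,r/8))\le r\,\de(z,r)^{1-k}=\de(z,r)^{-k}\mu(B(z,r))\le c\,\nu(B(z,80r)).\tag{3.1}
\]

\subsection{Proof of Theorem 2 (a) and (b).}

As $\mu(\ar\Om)\le c$, we may assume that $\la$ is large. We claim that for $\mu$ almost every $z\in E_\la$ there is $s<10^{-6}$ with
\[
\de(z,s)^{-k}\ge\la/c\quad\mbox{and}\quad\mu(B(z,400s))\le c\,\mu(B(z,s)).\tag{3.2}
\]
Let $p<2$. Then $\de(z,r)^{-k}\le\la$ for all $r\ge10^{-6}$. Choose $s$ so that $\de(z,s)^{-k}>\la$ and $s$ exceeds half the supremum of the radii with this property. Then $\de(z,r)\le\de(z,s)$ for $r\ge2s$, and (3.2) follows.

Let $p>2$. Take $r<10^{-6}$ with $\de(z,r)^{-k}>\la$, and let $j$ be the first index in (2.7) for $\sigma=\mu$, $C=400$. Then $\de(z,400^{-j}r)\le\de(z,r)$, so $s=400^{-j-1}r$ satisfies (3.2).

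By Vitali's lemma there are $z_i,s_i$ as in (3.2) such that the disks $B(z_i,80s_i)$ are disjoint and the disks $B(z_i,400s_i)$ cover almost all of $E_\la$. By (3.1) and (3.2),
\[
\mu(E_\la)\le c\sum_i\mu(B(z_i,s_i))\le\frac c\la\sum_i\nu(B(z_i,80s_i))\le\frac c\la.
\]
This proves (a).

For (b), let $H^1_\infty(E)<\ell$, where we may assume that $\ell$ is small. A disk of radius $r$ which meets $\ar\Om\sem E_\la$ has $\mu$ measure at most $2r\la^{-1/k}$. Therefore $\mu(E)\le c/\la+2\ell\la^{-1/k}$. The choice $\la=\ell^{p-2}$ gives $\mu(E)\le c\,\ell^{2-p}$. $\Box$

\subsection{Proof of Theorem 1 and Corollary 1.}

By [LNP11, Lemma 2.4], $\hat\mu$ and $\mu$ are mutually absolutely continuous. So $\hat\mu(B(z,r))/\mu(B(z,r))$ has a positive finite limit almost everywhere, and it suffices to prove Theorem 1 for $\mu$.

Let $F$ be one of the compact sets in Theorem 4 (b). Then $\mu|_F=f\,H^1|_F$ with $0<f<\infty$. At almost every $z\in F$ we have $\mu(F\cap B(z,r))/\mu(B(z,r))\to1$ and $\mu(F\cap B(z,r))/r\to2f(z)$. This proves (a).

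Let $p<2$. By Theorem 2 (a), $\limsup_{r\to0}\de(z,r)<\infty$ for $\mu$ almost every $z$. If this upper limit is also positive, then $z$ satisfies the hypothesis of Theorem 4 (a). So it is zero almost everywhere off $K$, which is (b).

Let $p>2$. By Theorem 2 (a), $\liminf_{r\to0}\de(z,r)>0$ for $\mu$ almost every $z$. If this lower limit is also finite, then $z$ again satisfies the hypothesis of Theorem 4 (a). This gives (c).

Corollary 1 follows from the density theorems for Hausdorff and packing measures [Mat95, chapter 6]. Here we use that $K$ lies in countably many Lipschitz graphs, and that $H^1$ almost every point of a rectifiable Jordan curve is a cone point. $\Box$

\subsection{Proof of Theorem 2 (c).}

If $H^1(K)=0$, then by Theorem 1, $\de(z,r)^{-k}\to0$ for $\mu$ almost every $z$. By (2.7) with $\sigma=\nu$, $C=8$, and (3.1), for $\nu$ almost every $z$ there are arbitrarily small $r$ with
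\[
\frac{\nu(B(z,r))}{\mu(B(z,r))}\le c\,\de(z,r)^{-k}.\tag{3.3}
\]
Thus the part of $\nu$ which is absolutely continuous with respect to $\mu$ is zero. Consequently the left side of (3.3) tends to $\infty$ for $\nu$ almost every $z$, and $\nu(E_\la)=\nu(\ar\Om)\ge1/c$ for every $\la$.

Let $\la$ be large. For $z\in E_\la$ choose $s<10^{-6}$ with $\de(z,s)^{-k}>\la$, exceeding half the supremum of such radii. These radii tend to $0$ uniformly as $\la\to\infty$. Moreover,
\[
\de(z,r)^{-k}\approx\la\quad\mbox{for }s\le r\le3200s.\tag{3.4}
\]
For $p<2$ this follows from $\de(z,r)\ge(s/r)\de(z,s)$ and the choice of $s$. For $p>2$ and $\ar\Om$ a quasicircle, it follows from the choice of $s$ and the doubling property of $\mu$ proved in [BL05]. In the latter case the constants also depend on $\Om$.

Choose $z_i,s_i$ by Vitali's lemma as before, now covering all of $E_\la$, and put $E=\ar\Om\cap\bigcup_iB(z_i,s_i)$. By (3.1) and (3.4),
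\[
c^{-1}\le\sum_i\nu(B(z_i,400s_i))\le c\la\sum_i\mu(B(z_i,s_i))=c\la\,\mu(E).
\]
By (3.4), $E\subset E_{\la/c}$, which proves the last statement of (c). If $p<2$, then (3.1) and (3.4) also give
\[
H^1_\infty(E)\le\sum_is_i\le c\,\la^{(1-k)/k}\sum_i\nu(B(z_i,80s_i))\le c\,\la^{1/(p-2)}.
\]
Choosing $\la$ so that the right side equals $\ell$ completes the proof. $\Box$

\section{Proof of Theorem 3.}

\subsection{Construction of $\nu$.}

In $D$ write $\nabla u=g\,n$, where $n=(\cos\he,\sin\he)$, and put $\tau=(-\sin\he,\cos\he)$ and $\rho=\log g$. The angle $\he$ is only locally defined, but its gradient is single valued. Subscripts $n$ and $\tau$ denote directional derivatives. Since $\nabla\cdot n=\he_\tau$, the equations $\mathrm{curl}(gn)=0$ and $\nabla\cdot(g^{p-1}n)=0$ read
\[
\he_n=\rho_\tau,\qquad\he_\tau=-(p-1)\rho_n.\tag{4.1}
\]
In particular $|\nabla\he|\approx|\nabla\rho|\approx|D^2u|/g$. The field
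\[
Y=(\he_y,-\he_x)=\he_\tau n-\he_n\tau
\]
is divergence free, and by (4.1),
\[
\Delta u=g(\rho_n+\he_\tau)=k\,g\,\he_\tau=k\lan\nabla u,Y\ran.
\]
Hence, for each $t\ge0$, the field $X_t=\nabla u-k(u-t)Y$ is divergence free in $D$. By Lemma 2.2,
\[
u|Y|\le c\,u/d\le c\,g\quad\mbox{in }\Om\sem B(0,5/4).\tag{4.2}
\]

Let $\phi$ be smooth and vanish near $\bar B(0,5/4)$. On $\{u=t\}$ we have $X_t=\nabla u$, so the divergence theorem gives
\[
\int_{\{u=t\}}\phi\,g\,dH^1=-\int_{\{u>t\}}\lan X_t,\nabla\phi\ran\,dA.
\]
By (4.2), $|X_t|\le cg$ in the last integral, and $g$ is integrable. So the positive measures on the left converge as $t\to0$ to a measure $\nu$ on $\ar\Om$, with
\[
\int\phi\,d\nu=-\int_\Om\lan X_0,\nabla\phi\ran\,dA.\tag{4.3}
\]
Subtracting these two identities and using (4.2) again, we obtain
\[
\int_{\{u=t\}}\phi\,g\,dH^1\le\int\phi\,d\nu+c\int_\Om\min(1,t/u)\,g\,|\nabla\phi|\,dA.\tag{4.4}
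\]

Taking $\phi=1$ outside $B(0,3/2)$ in (4.3) gives $\nu(\ar\Om)\le c$. Taking for $\phi$ a cutoff function, and using H\"older's inequality and Lemma 2.1 (a), gives
\[
\nu(B(w,r/4))\le\frac cr\int_{B(w,r/2)}g\,dA\le c\,M(w,r).
\]
This is the left hand inequality in Theorem 3.

\subsection{The lower bound for $\nu$.}

\head{Lemma 4.5.} {\em Let $w\in\ar\Om$, and suppose that $B(w,32r)\cap B(0,5/4)=\es_{}\!\!\emptyset$ and $M(w,8r)\le b\,M(w,r)$. Then $M(w,r)\le c(p,b)\,\nu(B(w,4r))$.}

\medskip\noindent{\bf Proof:} After a dilation and multiplication of $u$ by a constant, we may assume that $r=1$ and $M(w,1)=1$. Put $\ep=\nu(B(w,4))$. Choose $\psi\in C_0^\infty(B(w,4))$ with $0\le\psi\le1$, $|\nabla\psi|\le1$, and $\psi=1$ on $B(w,2)$. For $t>0$ set
\[
a(t)=\int_{\{u=t\}}\psi^2g\,dH^1,\quad\ell(t)=\int_{\{u=t\}}\psi\,dH^1,\quad v(t)=\int_{\{u=t\}\cap B(w,4)}g^{-1}dH^1,
\]
\[
\beta(t)=\int_t^\infty\frac{\ell(s)}s\,ds,\qquad h(t)=\int_0^t\ell(s)\,ds+t\beta(t).
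\]
The function $h$ is finite, and it is nondecreasing since $h'=\beta$. By Schwarz's inequality, the coarea formula, and (4.4) with $\phi=\psi^2$,
\[
\ell^2\le a\,v,\qquad\int_0^\infty v\,dt\le16\pi,\qquad a\le\ep+c\,h.\tag{4.6}
\]
Each circle $\ar B(w,s)$, $1<s<2$, meets $\ar\Om$, because $\ar\Om$ is connected. By the maximum principle it also contains a point where $u\ge1$. So it meets $\{u=t\}$ for each $t\in(0,1)$. It follows that
\[
\ell(t)\ge1\quad\mbox{and}\quad\beta(t)\ge\log(1/t)\quad\mbox{for }0<t<1.\tag{4.7}
\]
From (4.6) and the monotonicity of $h$,
\[
\int_0^t\ell\,ds\le\big[16\pi t\,(\ep+c\,h(t))\big]^{1/2}\le\tfrac12h(t)+c\,(t+\ep).
\]
Hence $h(t)\le2t\beta(t)+c(t+\ep)$.

We may suppose that $\ep<1/2$. Then (4.6) and (4.7) show that $a(t)\le c\,t\beta(t)$ for $\ep<t<1/2$. For these $t$,
\[
-\frac{\beta'(t)}{\beta(t)}=\frac{\ell(t)}{t\beta(t)}\le\frac{\ell(t)^2}{t\beta(t)}\le c\,v(t).
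\]
Integrating this inequality, and using (4.7) and Lemma 2.1 (a), we find
\[
\log(1/t)\le\beta(t)\le c\,\beta(1/2)\le2c\int_{B(w,4)}g\,dA\le c'b\quad\mbox{for }\ep<t<1/2,
\]
where $c'=c'(p)$. Therefore $\ep\ge e^{-c'b}$. $\Box$

\medskip
We remove the hypothesis on $M(w,8r)$ by an iteration of Carleson--Domar type. Let $z\in\ar\Om$, let $\ze\in\bar B(z,8s)$ satisfy $u(\ze)=M(z,8s)$, and let $z'\in\ar\Om$ be a point nearest to $\ze$. Then $|z'-z|\le16s$. Harnack's inequality along the segment from $\ze$ towards $z'$ gives $M(z,8s)\le c_*M(z',s/2)$, with $c_*=c_*(p)$. So, with $b=2c_*$,
\[
\mbox{either}\quad M(z,8s)\le b\,M(z,s)\quad\mbox{or}\quad M(z',s/2)>2M(z,s).
\]
Start with $(z,s)=(w,r)$, where $r\le10^{-2}$, and pass to $(z',s/2)$ as long as the first alternative fails. Since $u\le1$, the process stops. It stops at a pair $(z,s)$ with $|z-w|\le32r$ and $s\le r$, to which Lemma 4.5 applies. Thus
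\[
M(w,r)\le M(z,s)\le c\,\nu(B(z,4s))\le c\,\nu(B(w,40r)).
\]

Finally, take $w\in\ar\Om$ with $|w|=2$. Comparison with the radial $p$ harmonic function in $B(0,2)\sem\bar B(0,1)$ gives $M(w,10^{-2})\ge1/c$. So $\nu(\ar\Om)\ge1/c$, and Theorem 3 is proved. $\Box$

\section{Proof of Theorem 4.}

\subsection{Proof of Theorem 4 (a).}

\head{Lemma 5.1.} {\em For each $b>1$, the function $u|D^2u|^2$ is integrable over the set $\{z\in\Om\sem B(0,3/2):\ 1/b\le g(z)\le b\}$.}

\medskip\noindent{\bf Proof:} Let $\mathcal B=g^{p-2}(I+(p-2)\,n\otimes n)$ and $L=\nabla\cdot(\mathcal B\nabla)$, and put $S=g^{2-p}$. We have $\mathcal B\nabla u=(p-1)g^{p-2}\nabla u$, and by (4.1),
\[
\mathcal B\nabla S=(2-p)\big[(p-1)\rho_nn+\rho_\tau\tau\big]=(p-2)Y.
\]
So $Lu=LS=0$, and $L(e^{-S})=e^{-S}\lan\mathcal B\nabla S,\nabla S\ran\ge0$.

For small $t$, apply the divergence theorem in $\{u>t\}\sem\bar B(0,3/2)$ to the field
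\[
(u-t)\mathcal B\nabla e^{-S}-e^{-S}\mathcal B\nabla u,
\]
whose divergence is $(u-t)L(e^{-S})$. Its outward flux through $\{u=t\}$ is
\[
(p-1)\int_{\{u=t\}}e^{-S}g^{p-1}dH^1\le(p-1)\mu(\ar\Om).
\]
Its flux through $\ar B(0,3/2)$ is bounded independently of $t$. Letting $t\to0$, we see that $u\,L(e^{-S})$ is integrable over $\Om\sem B(0,3/2)$. Since $p\ne2$ and $|\nabla\rho|\approx|D^2u|/g$, we have $|D^2u|^2\le c(p,b)L(e^{-S})$ where $1/b\le g\le b$. $\Box$

\head{Lemma 5.2.} {\em There exist $\ep_0>0$ and $c_1\ge1$, depending only on $p$, with the following property. Let $\ze\in\Om$, $r=d(\ze)\le1/(4c_1)$, and $\gamma=g(\ze)$. If
\[
\int_{\Om\cap B(\ze,c_1r)\cap\{\gamma/2\le g\le2\gamma\}}u|D^2u|^2\,dA\le\ep_0\gamma^3r,
\]
then $\mu(K\cap B(\ze,c_1r))\ge\gamma^{p-1}r/c$.}

\medskip\noindent{\bf Proof:} Recall that $u(\ze)/\gamma\approx r$. After a similarity and multiplication of $u$ by a constant, we may assume that $\ze=(0,1)$, $u(\ze)=1$, and $\nabla u(\ze)=e_2=(0,1)$. If $c_1$ is large, the integral of $u|D^2u|^2$ over $\Om\cap B(\ze,20)\cap\{1/2\le g\le2\}$ is then at most $\ep=c\ep_0$. We must show that $\mu(K\cap B(\ze,20))\ge1/c$ when $\ep$ is small. Put
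\[
G=\{z\in\Om\cap B(\ze,10):\ |\nabla u(z)-e_2|<1/10\}.
\]
For $z\in\Om\cap\bar G$ we have $u(z)\approx d(z)$. By Lemma 2.2 there is $c_2\ge10$ such that, for these $z$, the disk $B(z,u(z)/c_2)$ lies in $\Om\cap B(\ze,20)$, and
\[
|\nabla u-\nabla u(z)|\le\tfrac1{20}\ \mbox{ in }B(z,u(z)/c_2),\qquad|D^2u(z)|^2\le c\,\ep\,u(z)^{-3}.\tag{5.3}
\]

Let $R=[-8,8]\times[1/10,3]$, and move from $\ze$ along any segment in $R$. As long as $|\nabla u-e_2|\le1/200$, we have $|u-y|\le1/20$, hence $u\ge1/20$, and (5.3) gives $|D^2u|\le c\sqrt\ep$. If $\ep$ is small, it follows by continuity that $R\subset G$ and
\[
|\nabla u-e_2|+|D^2u|\le c\sqrt\ep,\qquad|u-y|\le1/20\quad\mbox{in }R.\tag{5.4}
\]

Next we construct a Lipschitz graph. Let $T(x,y)=\{(x',y'):y+|x'-x|\le y'\le3\}$, and for $|x|\le4$ put
\[
\Phi(x)=\inf\{y\le1/10:\ T(x,y)\subset G\},\qquad z_x=(x,\Phi(x)).
\]
Since $u_y\ge9/10$ in $G$ and $u(x,1/10)\le3/20$, we have $|\Phi|\le1/10$. The function $\Phi$ has Lipschitz constant at most $1$, and the points strictly above its graph, up to height $3$, lie in $G$. In $G$ the derivative of $u$ in any unit direction within angle $\pi/4$ of $e_2$ is at least $1/2$. By continuity of $u$,
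\[
u(z')\ge u(z_x)+|z'-z_x|/2\quad\mbox{for }z'\in T(z_x).\tag{5.5}
\]
Define
\[
Z=\{x\in[-1,1]:z_x\in\Om\},\qquad Z'=\{x\in[-2,2]:z_x\in\Om,\ |\nabla u(z_x)-e_2|\ge1/20\}.
\]
We claim that
\[
H^1(Z)\le c\,H^1(Z')\quad\mbox{and}\quad H^1(Z')\le c\sqrt\ep.\tag{5.6}
\]

Let $x\in Z$. By (5.5), the compact set $T(z_x)$ lies in $\Om$. It is not contained in the open set $G$, by the definition of $\Phi(x)$. So it contains a point $z'=(x',y')$ with $|\nabla u(z')-e_2|=1/10$. This point is not in $R$, so $y'<1/10$ and $|x'-x|\le1/5$. It lies on or above the graph and is not in $G$, so $z'=z_{x'}$, and $u(z')\le3/20$. By (5.3), the interval with center $x'$ and radius $u(z')/(2c_2)$ is contained in $Z'$. By (5.5), $|x-x'|\le2u(z')$. Thus the maximal function of the indicator of $Z'$ is at least $1/c$ at $x$. The weak type inequality gives the first half of (5.6).

For the second half, extend $\Phi$ to be constant on each side of $[-4,4]$. Let $\varphi\ge0$ be smooth, with support in $(-1,1)$ and integral $1$, and let $\varphi_s(x)=s^{-1}\varphi(x/s)$. Put
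\[
P(x,s)=(\Phi*\varphi_s)(x)+2s,\qquad\Psi(x,s)=(x,P(x,s)).
\]
Then $|P_x|\le1$, $1\le P_s\le3$, and $s\le P-\Phi\le3s$. So $\Psi$ is a bi-Lipschitz map of $U=[-3,3]\times(0,1/2]$ into $G$, and $u\circ\Psi\ge9s/10$. Each second derivative of $P$ has the form $s^{-1}\Phi'*\eta_s$, where $\eta\in C_0^\infty$ has integral zero. Plancherel's theorem therefore gives
\[
\iint_Us\,|D^2P|^2\,dx\,ds\le c\,\|\Phi'\|_2^2\le c.\tag{5.7}
\]

In $G$ choose the branch of $\he$ near $\pi/2$, and set $W=\sqrt{p-1}\,\rho+i(\he-\pi/2)$ and $f=W\circ\Psi$. Then $|W|\approx|\nabla u-e_2|$ and $|\nabla W|\approx|D^2u|$. Hence $f$ is bounded, and
\[
\iint_Us\,|\nabla f|^2\,dx\,ds\le c\,\ep.\tag{5.8}
\]
By (4.1), $W_\tau=-i\sqrt{p-1}\,W_n$. So the derivative of $W$ along a real vector $\xi$ is $\kappa(\xi)W_n$, where $\kappa(\xi)=\lan\xi,n\ran-i\sqrt{p-1}\lan\xi,\tau\ran$ and $|\kappa(\xi)|\approx|\xi|$. It follows that $f_s=q\,f_x$, where $q=\kappa(\Psi_s)/\kappa(\Psi_x)$ satisfies
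\[
|q|\le c,\qquad|\nabla q|\le c\,(|\nabla f|+|D^2P|).
\]

Fix $0\le\chi\in C_0^\infty(-3,3)$ with $\chi=1$ on $[-2,2]$, and put $I(s)=\int\chi|f(x,s)|^2dx$. Then $I'=2\,\mathrm{Re}\int\chi\bar fqf_x\,dx$. Differentiating again and integrating by parts in $x$,
\[
I''=2\,\mathrm{Re}\int\big[\chi(\bar fq)_sf_x-(\chi\bar fq)_xf_s\big]dx.
\]
Therefore $|I''|\le c\int_{-3}^3(|\nabla f|+|D^2P|+1)|\nabla f|\,dx$. By (5.7), (5.8) and Schwarz's inequality, $\int_0^{1/2}s|I''(s)|\,ds\le c\sqrt\ep$. Since $\Psi(x,1/2)\in R$, (5.4) gives $I(1/2)+|I'(1/2)|\le c\sqrt\ep$. Taylor's formula now shows that $I(s)\le c\sqrt\ep$ for $0<s<1/2$. For $x\in Z'$ we have $\lim_{s\to0}|f(x,s)|\ge1/c$, so Fatou's lemma completes the proof of (5.6).

If $\ep$ is small, then by (5.6) the compact set $K'=\{z_x:|x|\le1\}\cap\ar\Om$ has $H^1(K')\ge1$. Each $z\in K'$ is a cone point. Moreover, (5.5) and Lemma 2.1 (c) give $\mu(B(z,s))\ge s/c$ for $z\in K'$ and all small $s$. By [Mat95, Theorem 6.9], $\mu(K')\ge H^1(K')/c\ge1/c$. $\Box$

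\medskip
We now prove Theorem 4 (a), with $c_0=2c_1+10$. For each integer $j\ge2$, let $\Lambda_j$ be the restriction of $u|D^2u|^2dA$ to the set in Lemma 5.1 with $b=j$. This measure is finite and singular with respect to $\mu$. So for $\mu$ almost every $z\in\ar\Om\sem K$,
\[
\lim_{r\to0}\frac{\mu(K\cap B(z,r))}{\mu(B(z,r))}=0\quad\mbox{and}\quad\lim_{r\to0}\frac{\Lambda_j(B(z,r))}{\mu(B(z,r))}=0\ \mbox{ for every }j.\tag{5.9}
\]
Suppose that such a point $z$ satisfies the hypothesis of Theorem 4 (a), with radii $r_i\to0$. Allow constants to depend on $b$. Then $\mu(B(z,c_0r_i))\approx r_i$, and Lemma 2.5 gives points $\ze_i\in\bar B(z,2r_i)$ with $d(\ze_i)\approx r_i$ and $g(\ze_i)\approx1$. Note that $B(\ze_i,c_1d(\ze_i))\subset B(z,c_0r_i)$. By the second limit in (5.9), Lemma 5.2 applies to $\ze_i$ for large $i$. It gives $\mu(K\cap B(z,c_0r_i))\ge r_i/c$, which contradicts the first limit. $\Box$

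\subsection{Proof of Theorem 4 (b).}

The set of $z\in\ar\Om$ for which a fixed open triangle with vertex $0$, translated by $z$, lies in $\Om$ is compact. Hence $K$ is a countable union of compact sets $F$ of the following kind. After a rotation, there are $m\ge1$ and $0<h<1/10$ such that $\mathrm{diam}\,F\le h/(1000m)$ and
\[
\{(x,y):\ m|x-x_z|<y-y_z<h\}\subset\Om\quad\mbox{for every }z=(x_z,y_z)\in F.
\]
Every compact subset of $F$ is of the same kind. By regularity of the measures, it is therefore enough to prove that $F$ lies in a Lipschitz graph, and that $\mu(F)=0$ if and only if $H^1(F)=0$. In this subsection constants may depend on $m$.

Let $\Gamma$ be the graph of $\Phi(x)=\min_{z\in F}(y_z+2m|x-x_z|)$. No point of $F$ lies in the cone at another, so $F\subset\Gamma$. Let $Q$ be an open rectangle centered at a point of $F$, with half width $h/(100m)$ and half height $h/10$. The graph $\Gamma$ divides $Q$ into an upper Lipschitz domain $Q^+$ and a lower one $Q^-$. From the cone condition,
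\[
(Q^+\cup(\Gamma\cap Q))\sem F\subset\Om,\quad\mbox{and}\quad d(\xi)\approx d(\xi,F)\ \mbox{ on this set}.\tag{5.10}
\]
A $p$ capacitary function for $Q^+$ is bounded by a constant multiple of $u$. So if $\mu(F)=0$, then Lemmas 2.4 and 2.3 give $H^1(F)=0$.

From now on assume that $H^1(F)=0$. Call the components of $(\Gamma\cap Q)\sem F$ {\em gaps}. Each gap lies in $\Om$ and borders exactly one component $V$ of $\Om\cap Q^-$. No component borders two gaps. Indeed, otherwise we could join the two gaps by an arc in $V$ and by an arc in $Q^+$, and obtain a closed curve in $\Om$ winding around a point of $F$.

Thus $J_V=\ar V\cap\Om\cap Q$ is either empty or a single gap. Let $F_V$ be the set of endpoints of $J_V$ which lie in $F$. By (5.10),
\[
d(\xi)\approx d(\xi,F_V)\quad\mbox{for }\xi\in J_V.\tag{5.11}
\]
Distances to the empty set are taken to be infinite.

Each $V$ is simply connected. In $Q\sem\bar J_V$, the function $u_V$, equal to $u$ in $V$ and to $0$ elsewhere, is locally as in Lemma 2.1. Let $\mu_V$ be its measure on $Q\sem\bar J_V$. We claim that
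\[
\sum_V\mu_V(E)\le\mu(E\sem F)\quad\mbox{for Borel sets }E\subset Q.\tag{5.12}
\]
As in (2.6), $\mu_V$ is the weak limit in $Q\sem\bar J_V$ of $g^{p-1}dH^1|_{V\cap\{u=t\}}$. The components $V$ are disjoint, so $\sum_V\mu_V\le\mu$. It remains to see that $\mu_V(F)=0$.

Given $z\in(F\cap\ar V)\sem\bar J_V$, take a small rectangle $Q'$, similar to $Q$ and centered at $z$, whose closure lies in $Q\sem\bar J_V$. Let $u'$ be $p$ harmonic in $Q'\cap Q^-$ with boundary values $u_V$. Then $u'\ge u_V$, and $u'$ is positive and vanishes on $\Gamma\cap Q'$. By Lemmas 2.3 and 2.4, $F$ has zero $\mu_V$ measure near $z$. This proves (5.12).

\head{Lemma 5.13.} {\em Let $\ze\in V\cup J_V$ be sufficiently close to $F$, and put $d=d(\ze)$. There is a disk $B_\ze\subset B(\ze,cd)$ with $d(B_\ze,J_V)\ge d/c$ and $d^{2-p}u(\ze)^{p-1}\le c\,\mu_V(B_\ze)$.}

\medskip\noindent{\bf Proof:} We first find a path from $\ze$ to $\ar\Om$, of length at most $cd$, which lies strictly below $\Gamma$ except possibly for its endpoints, and which stays at distance at least $d/c$ from $F_V$. Write $\ze=(x_1,y_1)$. If $\Phi(x_1)-y_1\ge10md$, then $d(\ze,\Gamma)>4d$, and a segment to a nearest point of $\ar\Om$ will do.

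Otherwise, choose $x'\in[x_1-3d,x_1-2d]$ and $x''\in[x_1+2d,x_1+3d]$ at distance at least $d/10$ from the abscissas of the points of $F_V$. There are at most two such points. The rectangle
\[
[x',x'']\times[y_1-20md,\,y_1+20md]
\]
has its top above $\Gamma$ and its bottom at least $14md$ below $\Gamma$. Its interior contains a point of the connected set $\ar\Om$, so its boundary contains a point $w_1\in\ar\Om$. By (5.10), $w_1$ is on or below $\Gamma$. Go from $\ze$ vertically down to the bottom, then along the bottom and, if necessary, up one side to $w_1$.

The last two pieces stay at distance at least $d/c$ from $F_V$. If $\xi$ is on the first piece and $z\in F$, then $|\ze-\xi|\le\Phi(x_1)-y_\xi\le(1+2m)|\xi-z|$. Hence $d\le|\ze-z|\le(2+2m)|\xi-z|$. So the path has the required properties.

Let $\sigma>0$ be small, and let $\ze'$ be the first point of the path with $d(\ze')=\sigma d$. Then $\ze'\in V$. If some $\xi\in J_V$ had $|\xi-\ze'|\le20\sigma d$, then $d(\xi)\le21\sigma d$, and (5.11) would give $d(\ze',F_V)\le c\sigma d$. We fix $\sigma=\sigma(m)$ so small that this is impossible. Then $B(\ze',20\sigma d)$ misses $\bar J_V$, and so $B(\ze',\sigma d)\subset V$. A point $w'\in\ar\Om$ nearest to $\ze'$ thus belongs to $\ar V$.

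Harnack's inequality along the path gives $u(\ze')\approx u(\ze)$. Now apply Lemma 2.1 (c) to $u_V$ at $w'$ with radius $2\sigma d$, and take $B_\ze=B(w',4\sigma d)$. $\Box$

\medskip
Let $C\ge10$ be a large constant, determined by the constants in Lemma 5.13. By (2.7), for $\mu$ almost every $z\in F$ there are arbitrarily small $r$ with $\mu(B(z,Cr))\le C^3\mu(B(z,r))$. We show that for such $z$ and $r$,
\[
\mu(B(z,r))\le c\,\mu(B(z,Cr)\sem F).\tag{5.14}
\]
Then almost no point of $F$ is a point of $\mu$ density for $F$, and so $\mu(F)=0$.

Let $\ze$ be the point given by Lemma 2.5, so that $d(\ze)\approx r$ and $r^{2-p}u(\ze)^{p-1}\approx\mu(B(z,r))$. If $\ze$ is on or below $\Gamma$, then (5.14) follows from Lemma 5.13 and (5.12).

Suppose that $\ze$ is above $\Gamma$, and put $a=z+(0,10mr)$. Join $\ze$ to $a$ by a vertical segment followed by a horizontal one. By (5.10) this path stays at distance at least $r/c$ from $\ar\Om$, so $u(a)\approx u(\ze)$. Let
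\[
O=\{(x,y):\ |x-x_z|<r,\ \Phi(x)<y<y_z+20mr\}.
\]
Let $\tilde u$ be $u(a)$ times the $p$ capacitary function of $O\sem\bar B(a,r/2)$, and let $\tilde\mu$ be its measure. Then $\tilde u\le cu$ by the comparison principle. By Lemma 2.1 (c) and Harnack's inequality,
\[
r^{2-p}u(a)^{p-1}\le c\,\tilde\mu(B(z,r/2)).
\]
Also $\tilde\mu(F)=0$, by Lemma 2.3.

By Vitali's lemma, the set $(\Gamma\cap B(z,r/2))\sem F$ is covered by disks $B(\ze_i,d_i/20)$ centered in it, where $d_i=d(\ze_i)$ and the disks $B(\ze_i,d_i/100)$ are disjoint. Let $V_i$ be the component with $\ze_i\in J_{V_i}$. Using Lemma 2.1 (c) for $\tilde u$, Harnack's inequality for $u$, and Lemma 5.13, we get
\[
\mu(B(z,r))\le c\sum_i\tilde\mu(B(\ze_i,d_i/20))\le c\sum_id_i^{2-p}u(\ze_i)^{p-1}\le c\sum_i\mu_{V_i}(B_{\ze_i}).
\]

For fixed $V$, the disks $B_{\ze_i}$ with $V_i=V$ have bounded overlap. Indeed, if $\xi\in B_{\ze_i}$, then $d_i\approx d(\xi,J_V)$ and $|\xi-\ze_i|\le cd_i$, while the disks $B(\ze_i,d_i/100)$ are disjoint. All the disks $B_{\ze_i}$ lie in $B(z,Cr)$. So the last sum is at most $c\sum_V\mu_V(B(z,Cr))$, and (5.14) follows from (5.12). This proves Theorem 4, and with it Theorems 1 and 2. $\Box$

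\end{document}
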